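# Semisimple field theories in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study field theories with values in the Chow rings of the moduli spaces of stable curves over a field of characteristic $p>0$.

We prove that a semisimple theory is determined by its intersection numbers. It follows that the Givental–Teleman classification holds modulo rational equivalence in characteristic $p$. In particular, every semisimple Chow field theory with unit is tautological and lifts to characteristic 0.

## 1. Definitions and results

Many natural classes on the moduli spaces of curves are calculated by means of the classification of semisimple cohomological field theories, conjectured by Givental [Gi] and proven by Teleman [Te]. The proof is topological and says nothing about cycles which vanish in cohomology. Pandharipande [Pa, Question 9] asked whether the classification holds in the Chow ring. We answer the question over fields of positive characteristic.

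Cycles need not lift to characteristic 0, so the problem cannot be reduced to the complex case. We work directly in characteristic $p$, by induction on the degree of branched covers. The covers may be wildly ramified or inseparable.

Let $k$ be an algebraically closed field of characteristic $p>0$. Varieties and stacks are over $k$, and Chow groups are taken with $\mathbb C$-coefficients.

**Definition 1.1.** Let $V$ be a finite dimensional $\mathbb C$-vector space with a nondegenerate symmetric form $\eta$. A **Chow field theory** is a system of $S_n$-invariant tensors
$$\Omega_{g,n}\in A^*(\overline M_{g,n})\otimes (V^*)^{\otimes n},\qquad 2g-2+n>0,$$
whose pull-back by each gluing map is obtained by contracting the tensors of the source with $\eta^{-1}$ at the node. A vector $\mathbf 1\in V$ is a **unit** if $\Omega_{0,3}(v,w,\mathbf 1)=\eta(v,w)$ and if inserting $\mathbf 1$ gives the pull-back by the forgetful map.

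The codimension 0 part $\omega$ of $\Omega$ is a TQFT, and $\omega_{0,3}$ defines a product on $V$. The theory is **semisimple** if $V$ has a basis of orthogonal idempotents $e_i$. With $\lambda_i=\eta(e_i,e_i)^{-1}$, we then have, for $n\ge 1$,
$$\omega_{g,n}(e_{i_1},\dots,e_{i_n})=\begin{cases}\lambda_i^{g-1}&\text{if } i_1=\dots=i_n=i,\\ 0&\text{otherwise.}\end{cases}$$

**Theorem 1.2.** *Let $\Omega$ and $\Omega'$ be semisimple Chow field theories on $(V,\eta)$ whose corresponding classes are numerically equivalent. Then $\Omega_{g,n}=\Omega'_{g,n}$ for all $n\geq 1$. If both theories have a unit, the equality also holds for $n=0$.*

Let $R(z)\in \mathrm{Id}+z\,\mathrm{End}(V)[[z]]$ satisfy $R(z)R^*(-z)=\mathrm{Id}$. Givental's theory $R.\omega$ is a sum over stable graphs of push-forwards from boundary strata. The vertices carry $\omega$, the legs carry $R^{-1}(\psi)$, and the edges carry
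$$\frac{\eta^{-1}-R^{-1}(\psi')\,\eta^{-1}R^{-1}(\psi'')^{\top}}{\psi'+\psi''}.$$
Additional legs carrying $\psi(\mathbf 1-R^{-1}(\psi)\mathbf 1)$ are summed over and forgotten. The formula defines a Chow field theory with unit, see [PPZ] and [Pa, Section 1.4]. The verification uses only the intersection theory of the boundary strata and is valid over every field.

**Theorem 1.3.** *Let $\Omega$ be a semisimple Chow field theory with unit over $k$. There is a unique $R$ for which*
$$\Omega=R.\omega$$
*in the Chow ring.*

Since the formula for $R.\omega$ is independent of the ground field, we obtain:

**Corollary 1.4.** *The classes of a semisimple Chow field theory with unit over $k$ are tautological. The theory is defined over $\mathbb F_p$ and is the reduction of a theory over $\mathbb Q$.*

For particular theories, graph sum formulas in the Chow ring can be obtained by torus localization, as in Janda's proof of Pixton's relations [Ja]. Theorem 1.3 uses only the axioms.

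In Section 3, we reduce Theorem 1.2 to the vanishing of certain additive invariants of curves. Additive classes are the logarithms of the invertible theories of Manin and Zograf [MZ]. We formulate additivity by specialization, in the manner of Kontsevich and Tschinkel [KT]. The vanishing is proven in Sections 4 and 5.

## 2. Specialization and descent

From now on, a **field** is an algebraically closed extension of $k$. A **valued field** is a field $K$ with a rank 1 valuation which is trivial on $k$. We write $O$ for the valuation ring and $\kappa$ for the residue field. We fix a codimension $d\ge1$.

A **model** of a field $K$ is a nonsingular projective variety $X$ with a point $x\in X(K)$. The model is **generic** if $x$ lies over the generic point of $X$.

**Lemma 2.1.** *Let $Z$ be a proper algebraic stack and let $z\in Z(K)$. There are a generic model $(X,x)$ and a morphism $X\to Z$ taking $x$ to $z$.*

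**Proof:** By Chow's lemma [Ol], we may assume that $Z$ is a projective scheme. Let $X$ be a nonsingular projective alteration of the closure of $z$, see [dJ]. The point $z$ lifts because $K$ is algebraically closed. ∎

By Lemma 2.1 applied to fiber products, the models of $K$ form a cofiltered category. We define
$$A(K)=\varinjlim_{(X,x)}A^d(X).$$
An element of $A(K)$ is **numerically trivial** if it has a numerically trivial representative.

Let $M$ be a nonsingular, connected, proper Deligne–Mumford stack. A class $\alpha\in A^d(M)$ has a value $\alpha(z)\in A(K)$ at every $z\in M(K)$. Pull-back by a surjection from a nonsingular projective variety is injective. Hence
$$\text{if $z$ lies over the generic point and }\alpha(z)=0,\text{ then }\alpha=0. \tag{1}$$

If $K$ is a valued field, every $K$-point of a model extends to $O$. Reduction of points defines a map
$$\mathrm{sp}:A(K)\to A(\kappa).$$
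We have $\mathrm{sp}\,\alpha(z)=\alpha(\bar z)$, where $\bar z\in M(\kappa)$ is the limit of $z$.

Let $U$ be a nonsingular quasi-projective variety, and let $K_U$ be an algebraic closure of $k(U)$. An **arc** centered at $u\in U(\kappa)$ is a $k$-embedding of $K_U$ in a valued field $K$ with residue field $\kappa$, for which the resulting $K$-point of $U$ reduces to $u$. A class $\alpha\in A(K_U)$ is **continuous** if its specialization along an arc depends only upon the center $u$. We then denote the specialization by $\alpha_u$.

The following result is a form of Kimura's descent theorem [Ki].

**Proposition 2.2.** *If $\alpha$ is continuous, there is a class $\beta\in A^d(U)$ such that*
$$\alpha_{f(y)}=(f^*\beta)(y)$$
*for every model $(Y,y)$ and every morphism $f:Y\to U$. If $U$ is projective and $\alpha$ is numerically trivial, then $\beta$ is numerically trivial.*

**Proof:** Represent $\alpha$ on a generic model $\overline X$ which maps to a projective closure of $U$. Let $X$ be the preimage of $U$. The map $\rho:X\to U$ is proper and generically finite, say of degree $\delta$.

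Every point $x\in X(\kappa)$ is the reduction of a $\kappa[[t]]$-point which dominates $X$: take algebraically independent power series for local coordinates at $x$. Passing to algebraic closures gives an arc, so
$$\alpha(x)=\alpha_{\rho(x)}. \tag{2}$$

Let $q_1,q_2$ be the projections of $X\times_UX$, and let $T\subset X\times_UX$ be a subvariety. By (1) and (2), the two pull-backs of $\alpha$ agree on an alteration of the closure of $T$ in $\overline X\times\overline X$. Therefore $q_1^*\alpha\cap[T]=q_2^*\alpha\cap [T]$.

Let $Z=\Delta_U^![X\times X]$ be the refined intersection class on $X\times_UX$. By [Fu, Chapter 8],
$$\rho^*\rho_*\alpha=q_{1*}(q_2^*\alpha\cap Z)=\alpha\cap q_{1*}Z=\delta\,\alpha .$$
Set $\beta=\rho_*\alpha/\delta$. The first claim follows from (2) and Lemma 2.1 applied to $Y\times_UX$. The second holds because pull-back and push-forward preserve numerical triviality. ∎

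A **curve** over a field is nonsingular and projective unless stated otherwise. Let $C$ be a connected curve over a valued field $K$. A **branch** $\xi$ of $C$ is an extension of the valuation to $K(C)$ whose residue field is transcendental over $\kappa$. The residue field is then the function field of a curve $C_\xi$ over $\kappa$. We write $O_\xi$ for the valuation ring. We will need three standard facts.

- **(B1)** If $\mathcal C$ is a nodal curve over $O$ with generic fiber $C$, the components of the special fiber are branches. All other branches have $C_\xi\cong\mathbb P^1$.
- **(B2)** The branches of the $x$-line are the Gauss valuations of the discs $|x-x_0|\le|\rho|$, where $x_0\in K$ and $\rho\in K^\times$.
- **(B3)** Let $C\to D$ be a finite map of degree $m$, and let $\xi$ be a branch of $D$. The integral closure of $O_\xi$ in $K(C)$ is free of rank $m$. Its reduction is $\prod_\zeta\kappa(C_\zeta)$, where $\zeta$ runs over the branches above $\xi$.

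For (B1) and (B2), see [BPR]. Statement (B3) follows from the stability theorem [Ku, Theorem 1.1], which says that $K(D)$ is defectless at $\xi$, and from the divisibility of the value group. No separability is required.

**Definition 2.3.** An **additive invariant** assigns to every connected curve $C$ over a field $K$ a class $a(C)\in A(K)$, subject to three conditions:

1. $a$ is compatible with isomorphisms and with $k$-embeddings of fields,
2. $a(\mathbb P^1)=0$,
3. $\mathrm{sp}\,a(C)=\sum_\xi a(C_\xi)$ over every valued field.

The sum is finite by (B1).

**Theorem 2.4.** *An additive invariant whose values are numerically trivial is zero.*

The proof is given in Sections 4 and 5. We first derive the results of Section 1.

## 3. The difference of two theories

Let $\Omega$ and $\Omega'$ be as in Theorem 1.2. They have the same TQFT $\omega$. Assume that they agree in codimension less than $d$ for all $n\ge1$, and let $a_{g,n}$ be the codimension $d$ part of $\Omega_{g,n}-\Omega'_{g,n}$. We must prove $a_{g,n}=0$ for $n\ge 1$.

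Numerical and rational equivalence agree on $\overline M_{0,n}$ by [Ke], so $a_{0,n}=0$.

A marking has **color** $i$ if it carries $e_i$. A set of markings is **mixed** if at least two colors occur. On a stable curve with colored markings, the gluing axiom gives
$$a=\sum_{c}\ \prod_{\text{edges }e}\lambda_{c(e)}\ \sum_{\text{vertices }v}a_v\prod_{v'\neq v}\omega_{v'},\tag{3}$$
where $c$ runs over the colorings of the edges of the dual graph.

Let $C$ be a connected curve of genus $g\ge1$ over $K$, and let $X$ be a nonempty finite list of colored points of $C$, not necessarily distinct. Mark each point of the support once, and insert there the product of its idempotents. We denote the resulting value of $a$ by $a(C;X)\in A(K)$.

**Proposition 3.1.** *If $X$ is mixed, then $a(C;X)=0$. If all points of $X$ have color $i$, then*
$$a_i(C)=\lambda_i^{1-g}\,a(C;X)$$
*is independent of $X$.*

The proof adapts the idea behind the contractibility of the space of finite subsets of a curve [BD, Section 3.4.1]: the union of subsets is an idempotent operation.

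**Proof:** Set $a_i(\mathbb P^1)=0$. We argue by induction on $g$. If the Proposition holds for the genera of all the normalized components $C_v$ of a stable curve, then (3) reduces to
$$a=\begin{cases}0&\text{if the markings are mixed,}\\ \lambda_i^{g-1}\sum_v a_i(C_v)&\text{if all markings have color } i.\end{cases}\tag{4}$$

We may assume that $X=(x_0,\dots,x_n)$ consists of distinct points. Let $i$ be the color of $x_0$, and fix $N\geq 2g+d+n$. For an effective divisor $E$, let $X\cup E$ be obtained by adding the points of $E$ with color $i$. We claim
$$a(C;X\cup E)=a(C;X)\quad\text{for all } E\in|2Nx_0|.\tag{5}$$

Choose a generic model $(B,b)$ mapping to $\overline M_{g,n+1}$ and taking $b$ to $(C,X)$. Let $\pi:\mathcal C\to B$ be the stable family marked by $x_0$ alone. Let $B^\circ$ be the locus of nonsingular fibers. The sheaf $\pi_*\mathcal O(2Nx_0)$ is locally free over $B^\circ$. By Lemma 2.1 applied to its Grassmannian of locally free quotients, we may assume that its restriction to $B^\circ$ extends to a vector bundle on $B$. Let $P\to B$ be the associated projective bundle of lines.

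The difference $a(C;X\cup E)-a(C;X)$ at the generic point of $P$ is a class $\alpha\in A(K_P)$. We check that $\alpha$ is continuous.

- Suppose an arc is centered over $B^\circ$. The stable limit consists of a nonsingular curve $\bar C$ with rational trees attached. By (3) and the vanishing in genus 0, each tree multiplies the idempotents which it carries. Hence $\mathrm{sp}\,\alpha=a(\bar C;\bar X\cup\bar E)-a(\bar C;\bar X)$.
- Suppose an arc is centered outside $B^\circ$. All components of the stable limit have genus less than $g$. By (4), $\mathrm{sp}\,\alpha=0$.

Proposition 2.2 now yields a class
$$\beta=\sum_{j=0}^d\beta_jh^j\in A^d(P),\qquad \beta_j\in A^{d-j}(B),$$
where $h=c_1(\mathcal O_P(1))$. Suppose $\beta\neq 0$, and let $j$ be maximal with $\beta_j\neq0$. Since $\alpha$ vanishes at the divisor $2Nx_0$ over $b$, we have $j>0$ by (1).

Choose a linear subsystem $\mathbb P^j\subset|Nx_0|$ over $k(B)$. The rules
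$$E\mapsto E+Nx_0,\qquad E\mapsto 2E$$
define rational maps from $B\times\mathbb P^j$ to $P$. They become morphisms $\phi_1,\phi_2$ on a nonsingular projective alteration, say of degree $\delta$. The two divisors determine the same marked curve, so $\phi_1^*\beta=\phi_2^*\beta$ by (1). Pushing forward to $B$, we find
$$\delta\,\beta_j=2^j\delta\,\beta_j,$$
a contradiction. Hence $\beta=0$, and (5) is proven.

Choose $E\in|2Nx_0|$ containing $x_1,\dots,x_n$. If $X$ is mixed, some point of $X\cup E$ carries two distinct idempotents, so $a(C;X)=0$. Otherwise, two applications of (5) give
$$a(C;X)=a(C;x_0\cup E)=a(C;x_0).$$
In particular, $a(C;x_0)=a(C;x_0,x_1)=a(C;x_1)$ for any two points of color $i$. ∎

**Proof of Theorem 1.2:** Equation (4) now holds for all stable curves. By stable reduction and (B1), each $a_i$ is an additive invariant. Its values are numerically trivial, so $a_i=0$ by Theorem 2.4. By Proposition 3.1 and (1), $a_{g,n}=0$ for $n\ge1$, which completes the induction on $d$.

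A unit is necessarily $\sum_ie_i$. If both theories have one, the case $n=0$ follows since pull-back to $\overline M_{g,1}$ is injective. ∎

**Proof of Theorem 1.3:** Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. The stacks $\overline M_{g,n}$ are smooth and proper over $\mathbb Z$. Their $\ell$-adic cohomology over $k$ is therefore identified with their cohomology over $\mathbb C$, compatibly with the tautological maps and classes.

The cycle class of $\Omega$ is thus a semisimple cohomological field theory with unit. Teleman's theorem states that such a theory equals $R.\omega$ in cohomology for a unique $R$, see [Te] and [Pa, Theorem 7]. The Chow field theories $\Omega$ and $R.\omega$ are then numerically equivalent, and Theorem 1.2 applies. ∎

## 4. Branched covers

Let $a$ be an additive invariant with numerically trivial values. We prove by induction on $m$:

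**$S(m)$.** *For every finite map $C\to D$ of connected curves of degree $e\le m$, we have $a(C)=e\cdot a(D)$.*

Theorem 2.4 follows by taking $D=\mathbb P^1$. Statement $S(1)$ is trivial. For the rest of the paper, we fix $m\geq2$ and assume $S(m-1)$.

Let $F\in K(D)[y]$ be monic of degree $m$, with irreducible factorization $\prod F_l^{e_l}$. Let $C_l\to D$ be the cover defined by $F_l$, and set
$$a(F)=\sum_le_l\,a(C_l).$$
If $K$ is valued and $\xi$ is a branch of $D$, set
$$a_\xi(F)=\sum_l e_l\sum_{\zeta\text{ above }\xi}a(C_{l,\zeta}).$$
Both classes are unchanged by affine substitutions in $y$, after which we rescale $F$ to be monic. By additivity,
$$\mathrm{sp}\,a(F)=\sum_\xi a_\xi(F).\tag{6}$$

We call $F$ **degenerate** if $F=(y-f)^m$ with $f\in K(D)$. An irreducible inseparable polynomial is not degenerate.

**Lemma 4.1.** *If $F\in O_\xi[y]$ and the reduction $\bar F$ is not degenerate, then $a_\xi(F)=a(\bar F)$.*

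**Proof:** For a branch $\zeta$ of $C_l$ above $\xi$, let $Q_\zeta$ be the minimal polynomial of $\bar y$ over $\kappa(D_\xi)$. Let $C'_\zeta$ be the curve defined by $Q_\zeta$, and let $f_\zeta$ be the degree of $C_{l,\zeta}\to C'_\zeta$. By (B3),
$$\bar F_l=\prod_\zeta Q_\zeta^{f_\zeta}.$$
Since $\bar F$ is not degenerate, every $f_\zeta$ is less than $m$. Hence $a(C_{l,\zeta})=f_\zeta\, a(C'_\zeta)$ by $S(m-1)$. ∎

The main step concerns covers of the line.

**Proposition 4.2.** *If $F\in K[x][y]$ is monic of degree $m$, then $a(F)=0$.*

We prove Proposition 4.2 in Section 5. Every finite extension of $K(x)$ is simple, because $[K(x):K(x)^p]=p$. Together with $S(m-1)$, the Proposition therefore shows that $a$ vanishes on all covers of $\mathbb P^1$ of degree at most $m$.

**Proof of $S(m)$:** Let $f:C\to D$ have degree $m$. We may assume that $D$ has positive genus. We will join $f$ to a totally split cover by a family over $\mathbb A^1$.

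The stack of stable maps is proper in every characteristic [AO]. By Lemma 2.1, there is a generic model $(B,b)$ over which $f$ extends to a map $f:\mathcal C\to\mathcal D$ of projective families of nodal curves.

Let $\mathcal D^\circ\subset\mathcal D$ be the open set where $\mathcal D\to B$ is smooth and $f$ is finite. It is dense in every fiber, and its complement has codimension at least 2. By the fiberwise criterion for flatness, $\mathcal A=f_*\mathcal O_{\mathcal C}$ is locally free of rank $m$ over $\mathcal D^\circ$.

Let $M=\dim B+2$. Choose an ample line bundle $L$ on $\mathcal D$ for which the global sections of each of the sheaves $\mathcal A\otimes L,L,\dots,L^m$ take arbitrary values at any $M$ distinct points. Consider polynomials
$$F=y^m+c_1y^{m-1}+\dots+c_m,\qquad c_i\in H^0(\mathcal D,L^i).$$
Call $F$ **good** if it is not degenerate on any component of any geometric fiber of $\mathcal D\to B$. We construct good polynomials by three dimension counts.

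*(i)* Let $F_0$ be the characteristic polynomial of a general section $s$ of $\mathcal A\otimes L$. Its coefficients extend from $\mathcal D^\circ$ to $\mathcal D$ because $\mathcal D$ is Cohen–Macaulay. The fibers of $\mathcal C$ are reduced. Hence, if $F_0$ is degenerate on a component $\Gamma$, then $s$ takes values in $1\otimes L$ along $\Gamma\cap\mathcal D^\circ$. For each fiber, this condition on $s$ has codimension at least $M>\dim B$. So $F_0$ is good.

*(ii)* A general section $s'$ of $L$ vanishes on no component of a fiber. So $F_1=y^{m-1}(y-s')$ is good.

*(iii)* Let $G=\sum_{i\ge1} c_iy^{m-i}$ be general, and set
$$F_\tau=(1-\tau)F_0+\tau F_1+\tau(1-\tau)G .$$
Fix $\tau\ne0,1$ and a component of a fiber. Degeneracy forces $F_\tau$ to have only one root at each of $M$ chosen points of the component. This condition on $G$ has codimension at least $M>\dim(B\times\mathbb A^1)$. So every $F_\tau$ is good.

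Let $U=B\times\mathbb A^1$, and let $\alpha=a(F_\tau)\in A(K_U)$. Apply (6) to an arc centered at $u=(t,\tau)$. The branches given by the components of $\mathcal D_t$ are evaluated by Lemma 4.1. All other branches are rational by (B1) and contribute 0 by Proposition 4.2. Hence $\alpha$ is continuous, with
$$\alpha_u=\sum_{\Gamma\subset\mathcal D_t}a(F_\tau|_\Gamma).$$

The class $\beta$ of Proposition 2.2 is pulled back from $B$. Evaluating at $(b,0)$ and $(b,1)$, we obtain $a(F_0)=a(F_1)$ on $D$. The right side is $m\cdot a(D)$. The curve $C$ has degree less than $m$ over the curve defined by the minimal polynomial of $s$, so the left side is $a(C)$ by $S(m-1)$. ∎

## 5. Covers of the line

We prove Proposition 4.2 by a second induction. We place $F$ in a complete family whose degenerations produce only simpler curves. The families resemble the weighted projective spaces of tails in the stable reduction of plane curve singularities [Ha].

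Write
$$F=y^m+\sum_{i=1}^m\sum_{j\geq0}c_{ij}\,x^jy^{m-i}.$$
We refer to $x^jy^{m-i}$ as the monomial $(i,j)$. Its **slope** is $j/i$. Define $(i,j)\prec(i',j')$ if the first slope is smaller, or if the slopes are equal and $i>i'$. Every monomial has finitely many predecessors.

For $F\ne y^m$, let $\mathrm{top}(F)$ be the largest monomial which occurs. We call $F$ **homogeneous** if all its monomials $(i,j)$ have the same slope.

When $p$ divides $m$, the term $y^{m-1}$ cannot be removed by a translation. We use instead a form of Hironaka's preparation [Hi]. Let $q$ be the largest power of $p$ dividing $m$. We call $F$ **clean** if $c_{qj}=0$ whenever $q$ divides $j$. A **translate** of $F$ is a polynomial $F(x+x_0,y+f(x))$.

**Lemma 5.1.**

1. *If the coefficients of $F$ lie in a field $K$, or in the ring $O$ of a valued field, then $F(x,y+f)$ is clean for some polynomial $f$ over the same ring.*
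2. *If all slopes of $F$ are at most $r$, the same holds for every clean translate.*
3. *If $F\neq y^m$ is clean, then $F$ is not degenerate, and all clean translates of $F$ have the same top monomial.*

Let $\mu=(i_0,j_0)$ be the top monomial of a clean polynomial, of slope $r\geq1$. Set $j_1=0$ if $i_0\ne q$. If $i_0=q$, let $j_1$ be the largest power of $p$ dividing $j_0$. We call $F$ **$\mu$-normal** if $F$ is clean, all its monomials are $\preceq\mu$, and $c_{i_0j_1}=0$.

**Lemma 5.2.**

1. *Let $G$ be clean and homogeneous with $\mathrm{top}(G)=\mu$. If $G(x+x_0,y+f)$ is $\mu$-normal, then $x_0=0$ and $f$ has no terms of degree other than $r$. In particular, the translate is homogeneous.*
2. *Every clean polynomial over a field with top monomial $\mu$ has a $\mu$-normal translate.*

Both Lemmas are proven in the Appendix.

**Proof of Proposition 4.2:** By Lemma 5.1, we may assume that $F$ is clean. The case $F=y^m$ is trivial. We argue by induction on $\mu=\mathrm{top}(F)$, for all fields at once. Let $r$ be the slope of $\mu$.

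If $r<1$, then $F$ has degree less than $m$ in $x$. Each component is a line or has degree less than $m$ over the $y$-line. So $a(F)=0$ by $S(m-1)$.

Let $r\ge1$. By Lemma 5.2, we may assume that $F$ is $\mu$-normal. Among the monomials allowed in a $\mu$-normal polynomial, call those of slope $r$ *leading* and the others *lower*. If no lower monomial occurs in $F$, then $F$ is homogeneous. Its components are closures of $\mathbb G_m$-orbits, so $a(F)=0$. It remains to treat polynomials in which both kinds of monomials occur.

*The parameter space.* For each lower monomial, let $w_{ij}=j_0i-i_0j>0$. Let $N$ be the product of the $w_{ij}$. Introduce coordinates $u_i$ for the leading monomials and $v_{ij}$ for the lower monomials by
$$c_{i,ri}=u_i^{Ni},\qquad c_{ij}=v_{ij}^{w_{ij}}.$$
The torus $\mathbb G_m^2$ acts by
$$(s,t)\cdot(u_i,v_{ij})=(s\,u_i,\ s^{Ni/w_{ij}}\,t\,v_{ij}).$$
The action changes $F$ by a rescaling of $x$ and $y$. The quotient
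$$P=\{u\ne0,\ v\neq0\}/\mathbb G_m^2$$
is a projective bundle over a projective space. A point $z$ of $P$ over a field determines a polynomial $F_z$ up to rescaling, and every polynomial under consideration arises in this way.

Let $\alpha\in A(K_P)$ be the value of $a$ on the generic polynomial. We will prove that $\alpha$ is continuous with
$$\alpha_z=a(F_z).\tag{7}$$
The class $\beta$ of Proposition 2.2 is then numerically trivial. Numerical and rational equivalence agree on $P$, so $\beta=0$. Hence $a(F_z)=0$ for all $z$, as required.

*Continuity.* An arc centered at $z$ gives, after rescaling, a $\mu$-normal polynomial $F\in O[x,y]$ with $\bar F=F_z$. We evaluate (6) using (B2). By Lemmas 4.1 and 5.1, the unit disc contributes $a(\bar F)$. We must show that every other disc
$$\xi=\{|x-x_0|\le|\rho|\}$$
contributes 0.

Suppose first that $\xi$ is not contained in the unit disc. Choose $\sigma\in K$ with $|\sigma|=\max(|x_0|,|\rho|)>1$, fix an $i_0$-th root of $\sigma$, and replace $F$ by
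$$\sigma^{-rm}F(\sigma x,\sigma^ry).$$
The new polynomial is $\mu$-normal over $O$. Its reduction is the leading form of $F_z$, which is homogeneous and different from $y^m$. In the new coordinate, either $\xi$ is the unit disc, or $|\rho|<1=|x_0|$. In the first case, $a_\xi(F)=0$ by Lemma 4.1.

We may therefore assume that $F\in O[x,y]$ is $\mu$-normal, $\bar F\neq y^m$, $x_0\in O$, $|\rho|<1$, and
$$\bar F\text{ is not homogeneous}\quad\text{or}\quad\bar x_0\neq0.\tag{8}$$

By Lemma 5.1, there is a clean translate $F'=F(x+x_0,y+f)$ with $f\in O[x]$. Let $c'_{ij}$ be its coefficients. All slopes of $F'$ are at most $r$, and
$$\mathrm{top}(\bar F')=\mathrm{top}(\bar F)\preceq\mu.$$
Choose $\theta\in K^\times$ with
$$|\theta|=\max_{i,j}\big(|c'_{ij}|\,|\rho|^j\big)^{1/i},$$
and set
$$F''=\theta^{-m}F'(\rho x,\theta y)\in O[x,y].$$
The monomials of $\bar F''$ are those which attain the maximum. Thus $\bar F''$ is clean and different from $y^m$. By Lemma 4.1,
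$$a_\xi(F)=a(\bar F'').$$
By the induction hypothesis, it suffices to prove $\mathrm{top}(\bar F'')\prec\mu$.

Monomials of slope less than $r$ precede $\mu$. Suppose a monomial $(i,j)$ of slope $r$ occurs in $\bar F''$. Then $|\theta|\le|\rho|^r$. On the other hand, each monomial of $\bar F'$ of slope $r'$ forces $|\theta|\geq|\rho|^{r'}$. Since $|\rho|<1$, the polynomial $\bar F'$ is homogeneous of slope $r$, and $|\theta|=|\rho|^r$. It follows that $|c'_{ij}|=1$, so $(i,j)$ occurs in $\bar F'$.

The $\mu$-normal polynomial $\bar F$ is a translate of $\bar F'$, with $x$ shifted by $-\bar x_0$. By Lemma 5.2 and (8), the top monomial of $\bar F'$ is not $\mu$. Hence
$$(i,j)\preceq\mathrm{top}(\bar F')\prec\mu .$$
We have proven (7). This establishes Proposition 4.2, and with it $S(m)$ and Theorem 2.4. ∎

**Remark 5.3.** For $m=p=2$ and $\mu=(2,3)$, the $\mu$-normal polynomials are
$$y^2+(c_{10}+c_{11}x)\,y+c_{23}\,x^3 ,$$
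and $P$ is a line which dominates the moduli of elliptic curves. The first Chern class of the Hodge bundle is an additive invariant of nonzero degree on $P$. The numerical hypothesis of Theorem 2.4 therefore cannot be omitted.

## Appendix. The proofs of the normal form lemmas

Write $c_i(x)$ for the coefficient of $y^{m-i}$ in $F$. In $k$, we have $\binom mq\ne0$ and $\binom mi=0$ for $0<i<q$. The coefficient of $y^{m-q}$ in $F(x,y+f)$ is
$$\binom mqf^q+\sum_{i=1}^q\binom{m-i}{q-i}c_i\,f^{q-i}.\tag{9}$$
If $f=\sum f_jx^j$, then $f^q=\sum f_j^qx^{qj}$.

**Proof of Lemma 5.1:** Let $r\geq 0$ bound the slopes of $F$, so that $\deg c_i\le ri$.

(1) Take $f$ of degree at most $r$ with unknown coefficients. Then (9) has degree at most $qr$. For $0\le j\le r$, the coefficient of $x^{qj}$ in (9) is $\binom mqf_j^q$ plus terms of total degree less than $q$ in the unknowns. The equations therefore define a finite free algebra of positive rank. They have a solution in $K$, and the solution is integral over the coefficient ring.

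(2) A shift of $x$ preserves the bounds $\deg c_i\le ri$. If $\deg f>r$, the term of highest degree in (9) comes from $f^q$, and the translate is not clean. Hence $\deg f\le r$, and the bounds are preserved.

(3) If $(y-f)^m$ is clean, then $f^q=0$. So a clean $F\ne y^m$ is not degenerate.

Now let $(i,ri)$ be the top monomial of $F$. In a clean translate, $\deg f\le r$. The terms of slope $r$ change only by the substitution $y\mapsto y+f_rx^r$, so we may assume that $r$ is an integer. Then $i\ne q$ because $F$ is clean. If $i<q$, the substitution leaves the coefficients of $y^{m-1},\dots,y^{m-i}$ in the leading form unchanged. If $i>q$, the coefficient of the monomial $(q,qr)$ in the translate is $\binom mqf_r^q$, so $f_r=0$. ∎

**Proof of Lemma 5.2:** We first note that $j_1<j_0$ and $\binom{j_0}{j_1}\neq0$ in $k$. If $i_0\neq q$, both statements are clear. If $i_0=q$, then $j_0\geq q$ because $r\ge1$, and $q\nmid j_0$ by cleanness. So $0<j_1<q<j_0$, and the binomial coefficient is nonzero by Lucas's theorem.

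(1) Let $\gamma\ne0$ be the coefficient of $\mu$ in $G$. No monomial with $i<i_0$ occurs in $G$. The coefficient of $y^{m-i_0}$ in the translate is therefore
$$\gamma\,(x+x_0)^{j_0}+\binom m{i_0}f^{i_0}.$$
The second summand has no $x^{j_1}$ term:

- if $i_0<q$, the binomial coefficient vanishes;
- if $i_0=q$, all exponents in $f^q$ are divisible by $q$;
- if $i_0>q$, then (9) equals $\binom mqf^q$, and cleanness forces $f=0$.

Hence $\gamma\binom{j_0}{j_1}x_0^{j_0-j_1}=0$, and $x_0=0$.

We have $\deg f\le r$ as above. If the lowest term of $f$ had degree $j<r$, the lowest term of (9) would have degree $qj$, contrary to cleanness.

(2) Let $F$ be clean with top monomial $\mu$, and let $G$ be its leading form. Take as unknowns $x_0$, of weight 1, and $f_j$ for $0\le j<r$, of weight $r-j$. The translate $F(x+x_0,y+f)$ has leading form $G$. It is $\mu$-normal if the coefficients of the monomials
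$$(i_0,j_1)\quad\text{and}\quad(q,qj),\ \ 0\le j<r,$$
vanish. The number of equations equals the number of unknowns.

The coefficient of $(i,j)$ in the translate has weighted degree at most $ri-j$ in the unknowns. Its part of degree $ri-j$ is the corresponding coefficient of the translate of $G$. For the listed monomials these degrees are positive, and by (1) the top parts have no common zero other than the origin. The equations therefore define a finite map between affine spaces of the same dimension. Such a map is surjective, so the equations have a solution. ∎
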